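\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\wh}{\widehat}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\cO}{\mathcal O}
\newcommand{\ff}{\mathbf f}

\begin{document}

\title[Wave maps on the half--plane]{Wave Maps on the Half--plane with Dirichlet Data in the Energy Space}
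\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider wave maps from a half--plane into an arbitrary compact Riemannian manifold, with time dependent Dirichlet data. We prove that smooth solutions are global when the initial energy and the scale invariant $\dot H^1$ norm of the boundary data are small. We also prove that the problem is well--posed in the energy space, globally for small data and locally for large data. The proof rests on an estimate for the linear Dirichlet problem in the null frame spaces of Tataru and Tao, and on a renormalization that uses the equation only inside the domain.
\end{abstract}

\maketitle

\section{Introduction}

Let $M\subset\R^m$ be an isometrically embedded compact Riemannian manifold without boundary, and let $U=\{z=(x,y)\in\R^2:y>0\}$. The subject of this paper is the initial-boundary value problem for wave maps $\phi:[0,T)\times U\to M$,
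\begin{equation}\label{WM}
\left\{
\begin{array}{l}
\phi_{tt}-\Delta\phi\perp T_\phi M,\quad z\in U,\ 0<t<T,\\
\phi(0,z)=\phi_0(z)\in M,\quad \phi_t(0,z)=\phi_1(z)\in T_{\phi_0(z)}M,\\
\phi(t,x,0)=g(t,x)\in M,\quad x\in\R,\ t>0.
\end{array}
\right.
\end{equation}
The scaling $\phi(t,z)\mapsto\phi(\lambda t,\lambda z)$ preserves the equation and the quantity
\begin{equation}\label{energy}
\|\nabla\phi_0\|^2_{L^2(U)}+\|\phi_1\|^2_{L^2(U)}+\|\nabla_{t,x}g\|^2_{L^2((0,\infty)\times\R)}.
\end{equation}
Thus $\dot H^1$ is the critical space for both $\phi_0$ and $g$. It is also the standard class of Dirichlet data that produce finite energy solutions of the linear wave equation, \cite{LLT}. Data in this class need not be continuous.

On the whole plane the theory is well developed. Local well--posedness in $H^s\times H^{s-1}$, $s>1$, is due to Klainerman, Machedon and Selberg, \cite{KM,KSe}. In \cite{Tat1}, Tataru introduced the null frame spaces and treated small data in the critical Besov space. Tao, \cite{Tao1}, proved global regularity for small energy when the target is a sphere, and Krieger, \cite{Kr}, did so for the hyperbolic plane. General compact targets and finite energy solutions were treated in \cite{Tat2}. For large energy see \cite{ST1,ST2,KS}.

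Much less is known in the presence of a boundary. If $g$ is constant and $M$ is a symmetric space, a geodesic reflection reduces \eqref{WM} to the Cauchy problem. No such reduction is available when $g$ varies, even for the sphere, or when $M$ has no symmetries. Energy methods give local solutions for sufficiently smooth data, see e.g.\ \cite{DH}. Smith and Sogge, \cite{SS}, used null form estimates to obtain $H^2$ solutions outside a convex obstacle in $\R^3$, and equivariant wave maps outside a ball were studied in \cite{KLS}. These works have constant boundary values. We are not aware of a global regularity theorem for \eqref{WM} under smallness of \eqref{energy}, or of a well--posedness theorem at this regularity. We prove both for every compact target.

It is convenient to unfold the two faces $\{t=0\}$ and $\{y=0\}$ into one plane. We set
\begin{equation}\label{glue}
(f,f_1)(x,y)=\begin{cases}(\phi_0,\phi_1)(x,y),&y>0,\\ (g(-y,x),0),&y<0,\end{cases}
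\end{equation}
and
$$
\cE(T)=\sup_{z_0\in\R^2}\int_{|z-z_0|<T}|\nabla f|^2+|f_1|^2\,dz,\qquad 0<T\le\infty.
$$
The data have \emph{finite energy} if $f\in H^1_{loc}(\R^2;M)$ and $\cE(\infty)<\infty$. The first condition includes the equality of traces $\phi_0|_{y=0}=g|_{t=0}$, and $\cE(\infty)$ is then \eqref{energy}. The data are \emph{smooth} if $\phi_0,\phi_1,g$ are smooth up to the boundary and compatible to all orders. This means that each $\p_t^kg(0,x)$ equals the value computed from the equation and the initial data. We say that data \emph{converge locally} if $(f,f_1)$ converges in $H^1_{loc}(\R^2)\times L^2_{loc}(\R^2)$.

As in \cite{Tat2}, rough solutions are understood as limits of smooth ones.

\begin{definition}\label{def:wp}
Let $X$ be a set of finite energy data. We say that \eqref{WM} is well--posed in $X$ on $[0,T)$ if\\
i) smooth data are dense in $X$ for local convergence, and they have smooth solutions on $[0,T)\times\overline U$;\\
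ii) the map from smooth data to $(\phi,\phi_t)$ extends to a map
$$X\to C\big([0,T);H^1_{loc}(\overline U)\times L^2_{loc}(\overline U)\big)$$
which is continuous for local convergence;\\
iii) each $\phi$ so obtained solves \eqref{WM} in the sense of distributions, and $\sup_t\|\nabla_{t,z}\phi(t)\|_{L^2(U)}^2\les\cE(\infty)$.
\end{definition}

We begin with the result on regularity.

\begin{theorem}\label{thm:reg}
There is $\eps_0=\eps_0(M)>0$ with the following property. If $0<T\le\infty$ and the data are smooth with $\cE(T)<\eps_0^2$, then \eqref{WM} has a unique smooth solution on $[0,T)\times\overline U$. In particular, the solution is global if \eqref{energy} is less than $\eps_0^2$.
\end{theorem}

The second result concerns rough data.

\begin{theorem}\label{thm:wp}
For every $0<T\le\infty$, the problem \eqref{WM} is well--posed on $[0,T)$ in the set of finite energy data with $\cE(T)<\eps_0^2$.
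\end{theorem}

\begin{rmk}
For any finite energy data, $\cE(T)\to0$ as $T\to0$. Hence Theorem~\ref{thm:wp} gives local well--posedness with no smallness assumption. Restarting Theorem~\ref{thm:reg} at a later time shows that breakdown requires concentration: if a smooth solution with $\nabla_{t,x}g\in L^2$ has maximal time $T^*<\infty$, then for all $t$ close to $T^*$ some disc of radius $2(T^*-t)$ carries energy at least $\eps_0^2/2$. Breakdown does occur for large data when $M=\mathbb S^2$, by \cite{RS} and finite speed of propagation. We do not claim uniqueness among all distributional solutions.
\end{rmk}

There are two difficulties. The first is linear. The spaces $S$ and $N$ of \cite{Tat1,Tao1} lie at the endpoint $b=\frac12$ of the $X^{s,b}$ scale. The usual way to impose a boundary condition is to solve on the whole space and correct the trace by a boundary operator, \cite{BSZ,CK}. We use the Fourier--Laplace form of this operator from Erdo\u{g}an and Tzirakis, \cite{ET}, who bounded its Klein--Gordon analogue in $X^{s,b}$ for $b\le\frac12$. At the endpoint their bound is square summable in the distance of the boundary frequency to the light cone, whereas summability is needed to land in $N$. We therefore treat the atoms of $N$ one at a time. Some are reflected, and the others are shown to have traces with better summability.

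The second difficulty is that the nonlinearity is not perturbative. The renormalizations in \cite{Tao1,Tat2} are built from Littlewood--Paley pieces of the solution, which satisfy neither the boundary condition nor a local equation. We decompose the data instead. We add their frequencies one at a time, and we transport a frame along the resulting sequence of exact solutions. Frequency truncated data and the linearized equation were used in \cite{Tat2}, and the addition of frequencies from low to high appears in \cite{KS}. Parallel transport across scales, with the connection written as an integral of the curvature, is the idea behind Tao's gauges, \cite{Tao1,Tao2}. In the form used here, every identity is local in space and time. The multilinear estimates on the whole plane can then be quoted without change.

The paper is arranged as follows. Section 2 describes the function spaces and the boundary operator, and derives the equation in the moving frame. Section 3 is devoted to the linear Dirichlet problem. In Section 4 we bound the frame and the terms of the renormalized equation. The two theorems are proved in Section 5. Section 6 is an appendix with some elementary lemmas.

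\subsection{Notation}
The Fourier variables dual to $t$ and $z=(x,y)$ are $\tau$ and $\zeta=(\xi,\eta)$. The \emph{frequency} of a point is $|\zeta|$, and its \emph{modulation} is $\big||\tau|-|\zeta|\big|$. We write
$$\Box=\p^\alpha\p_\alpha=\p_t^2-\Delta,\quad Q(u,v)=\p^\alpha u\,\p_\alpha v,\quad \p=\nabla_{t,z},\quad u[t]=(u(t),u_t(t)).$$
The Littlewood--Paley projections in $z$ are $P_k$, and $u_k=P_ku$; this convention does not apply to the data $\phi_0,\phi_1,f_1$ or to the members $\psi_i,\ff_i$ of a chain. The characteristic function of $\{\pm y>0\}$ is $\chi_\pm$, and $\cO F(x,y)=\operatorname{sign}(y)F(x,|y|)$ is the odd extension from $U$. We fix a smooth even function $\chi$ which equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Implicit constants may depend on $M$, but never on the time interval.

\section{Notion of a solution}

We first remove the constraint $\phi\in M$, by a device from \cite{Ha}. After a dilation, $M$ lies in the interior of the cube $(-\pi,\pi)^m$. Let $\iota$ be the reflection across $M$ in a tubular neighborhood. Average the Euclidean metric with its pullback by $\iota$ near $M$, patch with the Euclidean metric away from $M$, and extend periodically. This gives a smooth $(2\pi\Z)^m$--periodic metric on $\R^m$ which induces the given metric on $M$ and for which $\iota$ is an isometry near $M$. In particular $M$ is totally geodesic. Let $\Gamma$ and $R$ be the Christoffel symbols and the curvature of this metric. We study
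\begin{equation}\label{eq}
\cW(\phi):=\Box\phi+\Gamma(\phi)(\p^\alpha\phi,\p_\alpha\phi)=0
\end{equation}
for $\R^m$--valued maps and $\R^m$--valued data. For $M$--valued maps this is the equation in \eqref{WM}.

We use two standard consequences of the energy method, cf.\ \cite{DH}. First, smooth data which are constant outside a compact set have a maximal smooth solution. It continues as long as $\|\p\phi\|_{L^\infty(U)}+\|\p^2\phi\|_{L^2(U)}$ stays bounded. Indeed, under this bound the energy inequalities for higher tangential derivatives are successively linear in the top order norm, and normal derivatives are read off from the equation. Second, for $z_0\in\overline U$, a smooth solution is determined in the cone
\begin{equation}\label{cone}
K(z_0,r)=\{(t,z)\in[0,\infty)\times\overline U:\ t+|z-z_0|<r\}
\end{equation}
by the values of $(f,f_1)$ in the disc $B(z_0,r)$. Applying this to $\phi$ and $\iota\circ\phi$, we see that the solution takes values in $M$ in the cone if its data are admissible for \eqref{WM} in the disc.

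For a function $b(t,x)$, let $\mu=|\tau^2-\xi^2|^{1/2}$ and define the boundary operator $B=H+L$ by
\begin{align*}
Hb&=\frac1{4\pi^2}\int_{|\tau|>|\xi|}e^{i(t\tau+x\xi+y\mu)}\,\wh b(\tau,\xi)\,d\tau d\xi,\\
Lb&=\frac1{4\pi^2}\int_{|\tau|<|\xi|}e^{i(t\tau+x\xi)}\varrho(\mu y)\,\wh b(\tau,\xi)\,d\tau d\xi.
\end{align*}
As in \cite{ET}, $\varrho$ is a Schwartz function equal to $e^{-y}$ for $y\ge0$. Then $\Box Bb=0$ for $y>0$, and $Bb|_{y=0}=b$. We may take real parts at the end of any linear construction.

Let $I=[0,T]$ be a compact interval and $\Omega=I\times U$. We denote by $S$ and $N$ the spaces of functions on $I\times\R^2$ used in \cite{ST1}. We take them to be the closures of test functions, with the constants included in $S$. They are translation invariant, and they scale like $\phi$ and $\Box\phi$. Their norms decrease under restriction to subintervals. Elements $u$ of $S$ are continuous, and $\p u\in C(I;L^2)$.

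We need the following estimates from \cite{Tao1,Tat2}, which are collected in \cite[Proposition 2.3]{ST1}. There is $\delta>0$ such that, with $K$ denoting the largest of the input indices $k_r$,
\begin{align}
&\|u\|_S^2\sim\|u\|_{L^\infty}^2+\sum_k\|u_k\|_S^2,\label{F0}\\
&\|\p u_k\|_{L^\infty_tL^2_z}\les\|u_k\|_S\les\|\Box u_k\|_N+\|u_k[0]\|_{\dot H^1\times L^2},\label{F1}\\
&\|u_{<k+O(1)}v_k\|_S\les\|u\|_S\|v_k\|_S,\label{F2}\\
&\|P_k(u_{k_1}v_{k_2})\|_S\les2^{-\delta(K-k)}\|u_{k_1}\|_S\|v_{k_2}\|_S,\label{F3}\\
&\|P_k(u_{<k+O(1)}F_k)\|_N\les\|u\|_S\|F_k\|_N,\label{F4}\\
&\|P_kQ(v_{k_2},w_{k_3})\|_N\les2^{-\delta(K-k)}\|v_{k_2}\|_S\|w_{k_3}\|_S,\label{F5}
\end{align}
and
\begin{multline}\label{F6}
\|P_k(u_{k_1}Q(v_{k_2},w_{k_3}))\|_N\\
\les2^{-\delta(K-k)}2^{-\delta(k_1-\min(k_2,k_3))_+}\|u_{k_1}\|_S\|v_{k_2}\|_S\|w_{k_3}\|_S.
\end{multline}
Moreover, $S$ is an algebra, and the Moser estimate holds: if $G$ is bounded together with all its derivatives, then $u\mapsto G(u)$ maps bounded sets of $S$ to bounded sets of $S$.

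We also need the definition of $N$, see \cite[Section 10]{Tao1} and \cite[Section 5]{ST1}. It is the restriction to $I$ of a space on $\R^{1+2}$, which we denote by the same letter. For $\omega\in\mathbb S^1$, let $\|F\|_{L^1_\omega L^2}$ be the integral in $c$ of the $L^2$ norm of $F$ on the null plane $t+\omega\cdot z=c$. At frequency $\sim1$, the space $N$ is the atomic space generated by Schwartz functions $F$ of the following three types. Other frequencies are obtained by scaling.
\begin{itemize}
\item[(i)] $\|F\|_{L^1_tL^2_z}\le1$.
\item[(ii)] $F$ has modulation $\sim d$ and $\|F\|_{L^2}\le d^{1/2}$.
\item[(iii)] For a sign $\pm$ and a small dyadic $\theta$, we have $F=\sum_\kappa F_\kappa$, where $\kappa$ runs over a finitely overlapping cover of $\mathbb S^1$ by arcs of length $\sim\theta$. On the support of $\wh{F_\kappa}$ we have $\pm\tau>0$ and $\pm\zeta/|\zeta|\in\frac12\kappa$, and the modulation is at most a fixed small multiple of $\theta^2$. There are $\omega_\kappa\notin2\kappa$ such that
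\begin{equation}\label{atom}
\|F_\kappa\|_{L^1_{\omega_\kappa}L^2}\le a_\kappa D_\kappa,\qquad D_\kappa=\operatorname{dist}(\omega_\kappa,\kappa),\qquad\sum_\kappa a_\kappa^2\le1.
\end{equation}
\end{itemize}

Fix $\gamma=\frac18\min(\delta,1)$. For $j\in\Z$ we define spaces of functions concentrated near frequency $2^j$:
$$
\|u\|_{\cS_j}=\sum_k2^{\gamma|k-j|}\|u_k\|_S,\qquad\|F\|_{\cN_j}=\sum_k2^{\gamma|k-j|}\|F_k\|_N,
$$
$$
\|\ff\|_{\cD_j}=\sum_k2^{\gamma|k-j|}\|P_k\ff\|_{\dot H^1\times L^2}.
$$
Their elements are the sums of their dyadic pieces. As a set, $\cS_j$ does not depend on $j$, and it contains $C_c^\infty$ by \eqref{F1}. For coefficients we use
$$
\|a\|_{\cA_j}=\|a\|_S+\sum_k2^{\gamma(k-j)}\|a_k\|_S,
$$
which decreases with $j$. We denote by $\cS_j(\Omega)$ the space of restrictions to $\Omega$, with the quotient norm. In accordance with \eqref{glue}, we say that $u$ \emph{has data} $\ff=(f,f_1)$ if
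$$
u[0]=\ff\ \text{ in }U,\qquad u(t,x,0)=f(x,-t)\ \text{ for }t\in I.
$$

\begin{definition}\label{def:chain}
A chain with top $j$ consists of a point $p\in\R^m$ and of $\R^m$--valued $\psi_i\in\cS_i$ and $\ff_i\in\cD_i$, $i_0\le i\le j$, such that $\psi_i$ has data $\ff_i$ and each partial sum
$$\phi^i=p+\psi_{i_0}+\dots+\psi_i$$
solves \eqref{eq} in $\Omega$. Its end is $\phi=\phi^j$. Its size is $(\sum c_i^2)^{1/2}$, where $c_i=\|\psi_i\|_{\cS_i}+\|\ff_i\|_{\cD_i}$.
\end{definition}

Nothing is required of $\psi_i$ for $y<0$ except the bound on its norm. Since $\|P_k\psi_i\|_S\le2^{-\gamma|k-i|}c_i$, Young's inequality gives
\begin{equation}\label{orth}
\Big\|\p\sum_{i\ge l}\psi_i\Big\|_{L^\infty_tL^2_z}\les\Big(\sum_{i\ge l}c_i^2\Big)^{1/2}.
\end{equation}

We now derive the equation for a perturbation of the end of a chain. Put $\phi^{i_0-1}=p$. For $i-1\le s\le i$ set $\phi(s)=\phi^{i-1}+(s-i+1)\psi_i$, and transport the standard basis along this path:
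\begin{equation}\label{frame}
\p_sE(s)+\Gamma(\phi(s))(\psi_i,E(s))=0,\qquad E(i_0-1)=\mathrm{Id}.
\end{equation}
Parallel transport is an isometry, so $E(s)$ and $E(s)^{-1}$ are bounded pointwise by a constant depending only on $M$. Let $\nabla$ be the pullback connection and $A_\alpha(s)=E^{-1}\nabla_\alpha E$. Since $\nabla_sE=0$, we have $\p_sA_\alpha=E^{-1}R(\psi_i,\p_\alpha\phi(s))E$. Writing $E=E(j)$ and $A_\alpha=A_\alpha(j)$, we obtain
\begin{equation}\label{conn}
A_\alpha=\int_{i_0-1}^j\beta_a(s)\,\p_\alpha\phi^a(s)\,ds,\qquad\beta_a(s)=E(s)^{-1}R(\phi(s))(\psi_i,e_a)E(s).
\end{equation}
In $\Omega$ we have $\Box\phi(s)=-\Theta(s)$, where $\Theta(s)$ is the convex combination, with the weights defining $\phi(s)$, of $\Gamma(\phi^l)(\p^\alpha\phi^l,\p_\alpha\phi^l)$ for $l=i-1,i$. Therefore, in $\Omega$,
\begin{equation}\label{div}
\p^\alpha A_\alpha=V:=\int_{i_0-1}^j\big[Q(\beta_a(s),\phi^a(s))-\beta_a(s)\Theta^a(s)\big]\,ds.
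\end{equation}

At a solution of \eqref{eq}, the linearization of $\cW$ is the Jacobi operator
$$d\cW(\phi)\psi=\nabla^\alpha\nabla_\alpha\psi+R(\psi,\p^\alpha\phi)\p_\alpha\phi.$$
Hence $E^{-1}d\cW(\phi)(Ew)=\Box w+\cB w$ in $\Omega$, where
\begin{equation}\label{defB}
\cB w=2A^\alpha\p_\alpha w+Vw+A^\alpha A_\alpha w+E^{-1}R(\phi)(Ew,\p^\alpha\phi)\p_\alpha\phi.
\end{equation}
These identities hold in the sense of distributions. All factors are bounded with first derivatives in $L^2_{loc}$, and the only second derivatives of the chain that occur are $\Box\phi^i\in L^1_{loc}(\Omega)$.

Finally, let $\cR(\psi)=\cW(\phi+\psi)-\cW(\phi)-d\cW(\phi)\psi$, which contains no second derivatives. Then $\phi+Ew$ solves \eqref{eq} in $\Omega$ if and only if
\begin{equation}\label{renorm}
\Box w=-\cB w-E^{-1}\cR(Ew)\quad\text{in }\Omega.
\end{equation}
The right side is defined on $I\times\R^2$, and its restriction to $\Omega$ depends only on $w|_\Omega$.

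\section{A priori linear estimates}

The goal of this section is the following version of \eqref{F1} for the Dirichlet problem.

\begin{prop}\label{prop:lin}
For $F\in\cN_j$ and $\ff\in\cD_j$ there is a unique $u\in\cS_j(\Omega)$ with data $\ff$ such that $\Box u=F$ in $\Omega$. It satisfies
$$\|u\|_{\cS_j(\Omega)}\les\|F\|_{\cN_j}+\|\ff\|_{\cD_j}.$$
\end{prop}

For functions on $\R^{1+2}$ we put
$$
\|u\|_W=\|\Box u\|_N+\|u[0]\|_{\dot H^1\times L^2},\qquad[u]=\sup_k2^{|k|/3}\|u_k\|_W.
$$
By \eqref{F1}, $\|u\|_{\cS_0}\les[u]$. If $u$ has dyadic frequency and modulation $\sim d$, then the atoms (ii) and the Cauchy--Schwarz inequality in $\tau$ give
\begin{equation}\label{Xb}
\|u\|_W\les d^{1/2}\|\p u\|_{L^2}.
\end{equation}

\begin{lemma}[Boundary operator]\label{lem:B}
(a) We have
$$\|P_kHb\|_W\les\big\|(\mu|\tau|)^{1/2}\wh b\,\big\|_{L^2(|\xi|<|\tau|\sim2^k)}.$$
(b) If $\wh b$ is supported where $|\tau|<|\xi|\sim\lambda$ and $\mu\sim\nu$, then $P_kLb=0$ for $2^k\ll\lambda$, and
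$$\|P_kLb\|_W\les(\lambda\nu)^{1/2}\,\lambda2^{-k}\,\|b\|_{L^2}.$$
(c) If $\wh b$ is supported where $|(\tau,\xi)|\sim\lambda$, then
$$\|P_kBb\|_W\les\lambda\min(\lambda2^{-k},2^k\lambda^{-1})\|b\|_{L^2}.$$
\end{lemma}

\begin{proof}
The function $Hb$ is a free wave with $|\zeta|=|\tau|$. Part (a) follows from Plancherel's identity and the change of variable $\eta=\mu$, for which $|\tau|\,d\tau=\mu\,d\eta$.

For (b), the Fourier transform of $Lb$ is $\mu^{-1}\wh\varrho(\eta/\mu)\wh b$. Its part with $|\eta|\sim\sigma$ has frequency $\sim\lambda+\sigma$ and modulation $\sim(\nu^2+\sigma^2)/(\lambda+\sigma)$. The $L^2$ norm of this part is $\les\nu^{-1}\sigma^{1/2}(1+\sigma/\nu)^{-10}\|b\|_{L^2}$. By \eqref{Xb}, its $W$ norm is
$$\les\big((\lambda+\sigma)\nu\big)^{1/2}(\sigma/\nu)^{1/2}(1+\sigma/\nu)^{-9}\|b\|_{L^2}.$$
Summing over dyadic $\sigma$ with $\lambda+\sigma\sim2^k$ gives (b). Part (c) follows from (a) and from (b) summed over dyadic $\nu\les\lambda$.
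\end{proof}

\begin{lemma}[Source terms]\label{lem:atoms}
Let $F\in N$ have frequency $\sim1$. There is $u$ on $\R^{1+2}$ such that $\Box u=F$ for $y>0$, $u|_{y=0}=0$, and $[u]\les\|F\|_N$.
\end{lemma}

\begin{proof}
It is enough to consider one atom. We use two constructions. If
\begin{equation}\label{oddok}
\|P_k\cO F\|_N\les2^{-|k|/3},
\end{equation}
we solve $\Box u=\cO F$ with $u[0]=0$. The solution is odd in $y$ and has the required properties. Alternatively, we find $v$ with $\Box v=F$ and $[v]\les1$, and we show that its trace $b=v|_{y=0}$ satisfies $[Bb]\les1$. Then $u=v-Bb$ works.

\emph{Atoms of type (i).} Here \eqref{oddok} follows from Lemma~\ref{lem:cut} with $s=\pm\frac13$.

\emph{Atoms of type (ii).} Let $\wh v=\wh F/(|\zeta|^2-\tau^2)$. Then $\|v\|_{L^2}\les d^{-1/2}(1+d)^{-1}$, and $[v]\les1$ by \eqref{Xb}. The function $\wh b$ is a constant multiple of $\int\wh v\,d\eta$.

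If $d\ges1$, then $\|b\|_{L^2}\les d^{-3/2}$, and $|(\tau,\xi)|\les d$ on the support of $\wh b$. Lemma~\ref{lem:B}(c) gives
$$\|P_kBb\|_W\les\sum_\lambda\min(\lambda,\lambda^{-1/2})\min(\lambda2^{-k},2^k\lambda^{-1})\les2^{-|k|/2}.$$

If $d\ll1$, then $|\tau|\sim1$ and $|\tau^2-\xi^2-\eta^2|\les d$ on the support of $\wh v$. For fixed $(\tau,\xi)$, the set of such $\eta$ has measure $\les d/(\mu+d^{1/2})$. It is empty if $|\xi|>|\tau|$ and $\mu\gg d^{1/2}$. By the Cauchy--Schwarz inequality,
$$\int(\mu+d^{1/2})|\wh b|^2\,d\tau d\xi\les1.$$
Thus $[Hb]\les1$ by Lemma~\ref{lem:B}(a), and by Lemma~\ref{lem:B}(b),
$$[Lb]\les\sum_{\nu\les d^{1/2}}\nu^{1/2}d^{-1/4}\les1.$$

\emph{Atoms of type (iii).} By complex conjugation we may assume $\tau>0$. Note that $D_\kappa\ges\theta$. Integrating Lemma~\ref{lem:null} over $|\sigma|\les\theta^2$, we obtain
\begin{equation}\label{L2atom}
\|F_\kappa\|_{L^2}\les\theta a_\kappa,\qquad\|F\|_{L^2}\les\theta.
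\end{equation}

Fix a small dyadic constant $c$ and put $\vartheta=c^2\theta$. Below, norm bounds may depend on $c$, but the constants describing supports do not. By \eqref{L2atom}, the part of $F$ with modulation $\ges c\vartheta^2$ is a bounded combination of atoms of type (ii). We remove it by a smooth cutoff. On the support of $\wh{F_\kappa}$, this cutoff agrees with a bump function adapted to a $1\times\theta\times\theta^2$ box, whose kernel is bounded in $L^1$. So we may assume that \eqref{atom} and \eqref{L2atom} hold up to a constant, and that
\begin{equation}\label{near}
\tau^2-\xi^2=\eta^2+O(c\vartheta^2)\quad\text{on the support of }\wh F.
\end{equation}
Write $F=F^g+F^h$, where $\wh{F^g}=\chi((\tau^2-\xi^2)/\vartheta^2)\wh F$. Localized to $\tau\sim1$, this multiplier also has a kernel bounded in $L^1$, as one sees in the coordinates $\tau\pm\xi$. Hence \eqref{atom} and \eqref{L2atom} hold for both parts, up to a constant.

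We prove \eqref{oddok} for the glancing part $F^g$. On its Fourier support $|\eta|\les\vartheta$, so only $O(1)$ arcs contribute. Fix one of them and let $G=\chi_+F^g_\kappa$. Multiplication by $\chi_+$ does not enlarge the support in $(\tau,\xi)$, and it does not increase the $L^1_{\omega_\kappa}L^2$ norm.

Consider first the part of $G$ obtained with the multiplier $\chi(\eta/C\vartheta)$, where $C$ is a large absolute constant. It has modulation $O(\vartheta^2)$, and its directions are within $O(\vartheta)$ of $\kappa$. They meet $O(1)$ arcs $\kappa'$ of length $\sim c\theta$. For small $c$ these arcs satisfy $\omega_\kappa\notin2\kappa'$ and $\operatorname{dist}(\omega_\kappa,\kappa')\sim D_\kappa$, and $\vartheta^2\ll(c\theta)^2$. After a smooth angular partition, this part is a bounded multiple of an atom of type (iii) at scale $c\theta$.

For $|\eta|\sim\sigma\ge C\vartheta$, we have
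$$|\wh G(\tau,\xi,\eta)|\les\sigma^{-1}\int|\wh{F_\kappa^g}(\tau,\xi,\eta')|\,d\eta'.$$
So the corresponding part of $G$ has $L^2$ norm $\les\sigma^{-1/2}\theta^{3/2}$. It has frequency $\sim1+\sigma$ and modulation $\sim\sigma^2/(1+\sigma)$. Its $N$ norm is therefore $\les(\theta/\sigma)^{3/2}(1+\sigma)^{1/2}$. Summing over dyadic $\sigma$ gives $\|P_kG\|_N\les2^{-|k|}$. The same holds for the reflection of $G$ in $y$, which proves \eqref{oddok} for $F^g$.

It remains to treat $F^h$. By \eqref{near}, on its Fourier support we have
\begin{equation}\label{hyp}
\tau>|\xi|,\qquad\mu\ge\vartheta,\qquad|\eta|=\mu+O(c\vartheta^2/\mu).
\end{equation}
Let $v$ be the solution of $\Box v=F^h$ which vanishes at $t=-\infty$. Applying \eqref{F1} on $[-r,0]$ and letting $r\to\infty$, we get $[v]\les1$. We have $\wh v=\wh{F^h}/(|\zeta|^2-(\tau-i0)^2)$. For fixed $(\tau,\xi)$ this is convolution in $y$ with $e^{-i\mu|y|}/(2i\mu)$. Consequently
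$$
\wh b(\tau,\xi)=\frac1{2i\mu}\sum_\pm\wh{\chi_\pm F^h}(\tau,\xi,\pm\mu).
$$
By \eqref{hyp}, each $(\tau,\xi)$ lies in the projection of the support of $\wh{F^h_\kappa}$ for $O(1)$ arcs. In view of Lemma~\ref{lem:B}(a), it suffices to prove
\begin{equation}\label{trace}
\int\big|\wh{\chi_\pm F^h_\kappa}(\tau,\xi,\pm\mu)\big|^2\,\frac{d\tau d\xi}\mu\les a_\kappa^2.
\end{equation}

We take the plus sign; the other case is symmetric. Consider first those $(\tau,\xi)$ over which the support of $\wh{F^h_\kappa}$ contains a point with $\eta>0$. By \eqref{hyp}, the direction of $(\xi,\mu)$ is within $O(c\vartheta)$ of $\kappa$. Its distance to $\omega_\kappa$ is thus at least $D_\kappa/2$. On the cone we have $d\tau/\mu=d\eta/\tau$. Hence Lemma~\ref{lem:null}, applied to $\chi_+F^h_\kappa$, bounds this part of the integral by $O(a_\kappa^2)$.

Over the remaining $(\tau,\xi)$, the support lies in an interval of length $O(\vartheta^2/\mu)$ around $\eta=-\mu$. There
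$$\big|\wh{\chi_+F^h_\kappa}(\tau,\xi,\mu)\big|^2\les\frac1{\mu^2}\,\frac{\vartheta^2}\mu\int|\wh{F^h_\kappa}|^2\,d\eta.$$
Since $\mu\ge\vartheta$, this part contributes $\les\vartheta^{-2}\|F^h_\kappa\|_{L^2}^2\les a_\kappa^2$. This proves \eqref{trace}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lin}]
Uniqueness follows by odd reflection of a finite energy solution with zero data. For existence, note that $\|u\|_{\cS_j}\le2^{\gamma|k-j|}\|u\|_{\cS_k}$. By summation and scaling, it suffices to consider $j=0$ and $F,\ff$ of frequency $\sim1$ and norm at most $1$.

Extend $F$ to $\R^{1+2}$ and let $u^{(1)}$ be given by Lemma~\ref{lem:atoms}. Let $u^{(2)}=Bb$ with $b(t,x)=f(x,-t)$. By Lemma~\ref{lem:B}(c), $[u^{(2)}]\les1$. The sum $u^{(1)}+u^{(2)}$ satisfies the equation and the boundary condition. Put
$$(r,r')=\ff-(u^{(1)}+u^{(2)})[0].$$
Then $\nabla r$ and $r'$ are bounded in $\dot H^{1/4}\cap\dot H^{-1/4}$, and $r(x,0)=0$. The latter implies that $\p_y\cO r$ is the even extension of $\p_yr$. By Lemma~\ref{lem:cut}, $\nabla\cO r$ and $\cO r'$ are also bounded in $\dot H^{1/4}\cap\dot H^{-1/4}$. The free wave $u^{(3)}$ with $u^{(3)}[0]=(\cO r,\cO r')$ is odd, and $\|P_ku^{(3)}\|_S\les2^{-|k|/4}$. Since $\gamma<\frac14$, the function $u=u^{(1)}+u^{(2)}+u^{(3)}$ has all the required properties.
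\end{proof}

\section{Nonlinear estimates}

In this section $\psi_i\in\cS_i$, $i_0\le i\le j$, is any $\R^m$--valued sequence with $\|\psi_i\|_{\cS_i}\le c_i$ and $\sum c_i^2\le\eps^2$, where $\eps$ is sufficiently small depending on $M$. The objects $\phi(s)$, $E$, $\cB$ and $\cR$ are defined by the formulas of Section 2. The equation plays no role, and the constants do not depend on $p$, $i_0$ or $j$.

\begin{prop}\label{prop:frame}
For every smooth periodic function $G$ and all $s\le i\le j$,
$$\|G(\phi(s))\|_{\cA_i}\les_G1,\qquad\|E(s)\|_{\cA_i}+\|E(s)^{-1}\|_{\cA_i}\les1.$$
In particular, $\|\beta_a(s)\|_{\cS_i}\les c_i$ for $i-1<s<i$.
\end{prop}

\begin{prop}\label{prop:B}
We have $\|\cB w\|_{\cN_j}\les\eps^2\|w\|_{\cS_j}$.
\end{prop}

\begin{prop}\label{prop:R}
If $\psi,\psi'$ are $\R^m$--valued and have norm at most $\rho$ in $\cS_j$, then
$$\|E^{-1}(\cR(\psi)-\cR(\psi'))\|_{\cN_j}\les_\rho(\|\psi\|_{\cS_j}+\|\psi'\|_{\cS_j})\|\psi-\psi'\|_{\cS_j}.$$
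\end{prop}

We first transfer \eqref{F2}--\eqref{F6} to the weighted spaces.

\begin{lemma}\label{lem:prod}
(a) The space $\cA_j$ is an algebra, uniformly in $j$, and $\|u\|_{\cA_j}\les\|u\|_{\cS_j}$. If $G$ is bounded with all its derivatives, then $a\mapsto G(a)$ is bounded and Lipschitz on bounded subsets of $\cA_j$, uniformly in $j$.\\
(b) We have $\|au\|_{\cS_j}\les\|a\|_{\cA_j}\|u\|_{\cS_j}$.\\
(c) If $i\le j$, then
$$\sum_k2^{\gamma|k-j|+\gamma(i-k)_+}\|P_k(\beta u)\|_S\les\|\beta\|_{\cS_i}\|u\|_{\cS_j}.$$
\end{lemma}

\begin{proof}
The embedding in (a) is clear. Let $\Delta_ha=a(t,z+h)-a(t,z)$. Since $S$ is translation invariant, the usual description of Besov norms by differences gives
$$\|a\|_{\cA_j}\sim\|a\|_S+2^{-\gamma j}\int_{\R^2}\|\Delta_ha\|_S\frac{dh}{|h|^{2+\gamma}}.$$
The algebra property follows from that of $S$. The bound for $G(a)$ follows from the Moser estimate in $S$ and the formula
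$$\Delta_hG(a)=\Delta_ha\int_0^1G'(a+\sigma\Delta_ha)\,d\sigma.$$
The same formula for $G(a)-G(a')$ gives the Lipschitz bound.

For (b), we may take $u=u_{k_2}$. The term $a_{<k_2-10}u_{k_2}$ is covered by \eqref{F2}. By \eqref{F3}, with $K=\max(k_1,k_2)$,
$$\|a_{k_1}u_{k_2}\|_{\cS_j}\les2^{\gamma|K-j|}\|a_{k_1}\|_S\|u_{k_2}\|_S.$$
The sum over $k_2-10\le k_1\le\max(j,k_2)$ is $\les2^{\gamma|k_2-j|}\|a\|_S\|u_{k_2}\|_S$. The sum over larger $k_1$ is $\les\|a\|_{\cA_j}\|u_{k_2}\|_S$.

For (c), let $\varpi(k)=|k-j|+(i-k)_+$. This function has Lipschitz constant $2$, and $2\gamma<\delta$. By \eqref{F3}, the contribution of $\beta_{k_1}u_{k_2}$ is $\les2^{\gamma\varpi(K)}\|\beta_{k_1}\|_S\|u_{k_2}\|_S$. By \eqref{sort}, $\varpi(K)\le|k_1-i|+|k_2-j|$.
\end{proof}

\begin{lemma}\label{lem:tri}
Let $j_2\le j_3$, and let $v\in\cS_{j_2}$ and $w\in\cS_{j_3}$ have norm at most $1$. Then, with $J=\max(j_1,j_3)$ and $j_*=\min(j_1,j_3)$,
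\begin{equation}\label{T1}
\|uQ(v,w)\|_{\cN_J}\les2^{-\gamma(j_*-j_2)_+}\|u\|_{\cS_{j_1}}.
\end{equation}
If $j_3\le j$ and $i\le j$, then
\begin{equation}\label{T2}
\|\beta uQ(v,w)\|_{\cN_j}\les2^{-\gamma(i-j_2)}\|\beta\|_{\cS_i}\|u\|_{\cS_j}.
\end{equation}
If $j_2=j_3=j$, then
\begin{equation}\label{T3}
\|aQ(v,w)\|_{\cN_j}\les\|a\|_S.
\end{equation}
\end{lemma}

\begin{proof}
Summing \eqref{F6} over $k\le K+O(1)$, we have
$$\|u_{k_1}Q(v_{k_2},w_{k_3})\|_{\cN_J}\les2^{\gamma|K-J|-\gamma(k_1-k_2)_+}\|u_{k_1}\|_S\|v_{k_2}\|_S\|w_{k_3}\|_S.$$
By Lemma~\ref{lem:index}, the power of $2$ is at most
\begin{equation}\label{gain}
2^{-\gamma\max(0,\,j_*-j_2,\,k_1-j_2)}\prod_{r=1}^32^{\gamma|k_r-j_r|}.
\end{equation}
This gives \eqref{T1}. For \eqref{T2}, use \eqref{gain} with $j_1=j$ and with $\beta u$ in place of $u$. Since $(k_1-j_2)+(i-k_1)_+\ge i-j_2$, the claim follows from Lemma~\ref{lem:prod}(c).

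For \eqref{T3}, fix $k_2,k_3$ and let $K'=\max(k_2,k_3)$. At output frequency $2^k$, write $a=a_{<k-10}+\sum_{k_1\ge k-10}a_{k_1}$. We use \eqref{F4} and \eqref{F5} for the first term, and \eqref{F6} for the others. This yields
$$\|P_k(aQ(v_{k_2},w_{k_3}))\|_N\les2^{-\delta|K'-k|/2}\|a\|_S\|v_{k_2}\|_S\|w_{k_3}\|_S.$$
Since $\gamma<\delta/2$ and $|K'-j|\le|k_2-j|+|k_3-j|$, we can sum.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:frame}]
Suppose that a matrix function $X(s)$ satisfies $|X(s)|\les1$ pointwise, that $X(i_0-1)$ is constant, and that $\p_sX=YX$ or $\p_sX=XY$. Suppose also that on each interval $(i-1,i)$ the function $Y$ is continuous with values in $\cS_i$, with $\|Y(s)\|_{\cS_i}\les c_i$. We claim that $\|X(s)\|_{\cA_i}\les1$ for $s\le i$.

Solving the linear equation in the algebra $\cA_j$, we see that
$$\Lambda=\max_i\sup_{s\le i}\|X(s)\|_{\cA_i}$$
is finite. By Lemma~\ref{lem:prod}(b), $\|\p_sX\|_{\cS_i}\les\Lambda c_i$ on $(i-1,i)$. Hence, for $s\le i$,
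$$
\|P_kX(s)\|_S\les\Lambda\sum_{l\le i}2^{-\gamma|k-l|}c_l,\qquad\sum_k2^{\gamma(k-i)}\|P_kX(s)\|_S\les\Lambda\sum_{l\le i}2^{\gamma(l-i)}c_l.
$$
Together with \eqref{F0} and the pointwise bound, this gives $\Lambda\les1+\eps\Lambda$. The claim follows.

We apply it first to $X=\exp(\sqrt{-1}\,\phi^a(s))$, $a=1,\dots,m$. A smooth periodic function of $\phi(s)$ is a smooth compactly supported function of these exponentials. So Lemma~\ref{lem:prod}(a) gives the bound for $G(\phi(s))$, and also continuity in $s$. It follows that $Y=-\Gamma(\phi(s))(\psi_i,\cdot)$ satisfies the hypothesis, and the claim applies to $E$ and $E^{-1}$. The bound for $\beta_a$ follows from Lemma~\ref{lem:prod}(b).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:B}]
Let $\|w\|_{\cS_j}=1$. In \eqref{conn}, \eqref{div} and \eqref{defB} we split the integrals into the intervals $(i-1,i)$. On such an interval, $\p\phi(s)$ is a combination of the $\p\psi_l$, $l\le i$, with coefficients in $[0,1]$. We use Proposition~\ref{prop:frame} throughout.

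The term $A^\alpha\p_\alpha w$ consists of expressions $\beta(s)Q(\psi_l,w)$ with $l\le i\le j$. The first part of $Vw$ consists of expressions $wQ(\psi_l,\beta(s))$. The curvature term consists of expressions $uQ(\psi_l,\psi_i)$ with $l\le i$ and $\|u\|_{\cS_j}\les1$. We apply \eqref{T1} with $(j_1,j_2,j_3)=(i,l,j)$ in the first case, and with $(j,l,i)$ in the other two. Each of the three terms is bounded by
$$\sum_{l\le i}2^{-\gamma(i-l)}c_lc_i\les\eps^2.$$

The second part of $Vw$ consists of expressions $\beta(s)uQ(\psi_l,\psi_{l'})$ with $l\le l'\le i$ and $\|u\|_{\cS_j}\les1$. By \eqref{T2}, it is bounded by
$$\sum_{l\le l'\le i}2^{-\gamma(i-l)}c_lc_{l'}c_i\les\eps^3.$$

Finally, $A^\alpha A_\alpha w$ consists of expressions $\beta(s)\beta(s')wQ(\psi_l,\psi_{l'})$ with $s\in(i-1,i)$, $s'\in(i'-1,i')$, $l\le i$ and $l'\le i'$. The product $\beta(s)\beta(s')$ has norm $\les c_ic_{i'}$ in $\cS_{\max(i,i')}$. By \eqref{T2}, the total is bounded by
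$$\sum_{l\le i,\ l'\le i'}2^{-\gamma(\max(i,i')-\min(l,l'))}c_ic_{i'}c_lc_{l'}\les\eps^4,$$
since all four indices lie between $\min(l,l')$ and $\max(i,i')$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:R}]
By Taylor's formula, $E^{-1}\cR(\psi)$ is a sum of terms of the forms
$$a\,\psi\psi\,Q(\phi,\phi),\qquad a\,\psi\,Q(\phi,\psi),\qquad a\,Q(\psi,\psi).$$
Here $a$ is an entry of $E^{-1}$ times an average over $\sigma\in[0,1]$ of a smooth periodic function of $\phi+\sigma\psi$. Such a function is a smooth function of the products $\exp(\sqrt{-1}\,\phi^a)\exp(\sqrt{-1}\,\sigma\psi^a)$. By Proposition~\ref{prop:frame} and Lemma~\ref{lem:prod}(a), the map $\psi\mapsto a$ is bounded and Lipschitz from bounded sets of $\cS_j$ to $\cA_j$.

Expand $\p\phi=\sum\p\psi_i$. For the first form, \eqref{T1} gives the factor $\sum_{l\le i}2^{-\gamma(i-l)}c_lc_i\les1$. For the second, it gives $\sum_{i\le j}2^{-\gamma(j-i)}c_i\les1$. For the third we use \eqref{T3}. Each term is at least quadratic in $\psi$, so taking differences proves the claim.
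\end{proof}

\section{Well--posedness and regularity}

The estimates of the last two sections combine into a perturbation result whose constants do not depend on the length of the chain.

\begin{prop}\label{prop:step}
There are $\eps_1,r_1,C_1>0$, depending only on $M$, such that the following holds. Let $\phi$ be the end of a chain with top $j$ and size at most $\eps_1$.\\
(a) If $\|\ff\|_{\cD_j}\le r_1$, there is $\psi\in\cS_j$ with data $\ff$ such that $\cW(\phi+\psi)=0$ in $\Omega$ and $\|\psi\|_{\cS_j}\le C_1\|\ff\|_{\cD_j}$.\\
(b) If $\psi\in\cS_j$ has zero data and $\cW(\phi+\psi)=0$ in $\Omega$, then $\psi=0$ in $\Omega$.\\
(c) If $\psi\in\cS_j$ has data $\ff\in\cD_j$ and $d\cW(\phi)\psi=0$ in $\Omega$, then $\|\psi\|_{\cS_j(\Omega)}\le C_1\|\ff\|_{\cD_j}$.
\end{prop}

\begin{proof}
We first express the data in the moving frame. Let $v^i$ and $v$ be the free waves on the whole plane with Cauchy data $\ff_i$ and $\ff$. Let $\widetilde E$ be the frame \eqref{frame} built from $p$ and the $v^i$ in place of the $\psi_i$. Put $\mathbf g=(\widetilde E^{-1}v)[0]$. By \eqref{F1}, Proposition~\ref{prop:frame} and Lemma~\ref{lem:prod}(b),
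$$\|\mathbf g\|_{\cD_j}\les\|\ff\|_{\cD_j}.$$
The value of $E$ at a point is a smooth function of the values of $\psi_{i_0},\dots,\psi_j$ at that point, and $\widetilde E$ is the same function of the $v^i$. Therefore $E[0]=\widetilde E[0]$ in $U$, and $E(t,x,0)=\widetilde E(0,x,-t)$. It follows that $\psi$ has data $\ff$ if and only if $w=E^{-1}\psi$ has data $\mathbf g$.

For (a), map $w\in\cS_j(\Omega)$ to the solution with data $\mathbf g$ of the linear problem whose source is the right side of \eqref{renorm}. This does not depend on the extension of $w$. By Propositions~\ref{prop:lin}, \ref{prop:B} and \ref{prop:R}, the map is a contraction on a ball of radius $C\|\ff\|_{\cD_j}$ if $\eps_1$ and $r_1$ are small. We extend the fixed point to $I\times\R^2$ with comparable norm and put $\psi=Ew$.

In (c) we have $\Box w=-\cB w$ in $\Omega$. Hence $\|w\|_{\cS_j(\Omega)}\les\|\ff\|_{\cD_j}+\eps_1^2\|w\|_{\cS_j(\Omega)}$, and the last term can be absorbed.

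For (b), let $F\in\cN_j$ be the right side of \eqref{renorm}. Let $t_0$ be the largest time such that $w[t]=0$ in $U$ for all $t\le t_0$, and suppose that $t_0<T$. Put $I'=[t_0,t_0+\sigma]$ and $\Omega'=I'\times U$. Each $F_k$ is a limit in $N$ of $L^1_tL^2_z$ functions. So the $\cN_j$ norm of $F$ on $I'$ tends to zero with $\sigma$, by dominated convergence. By Proposition~\ref{prop:lin} on $I'$, so does $\|w\|_{\cS_j(\Omega')}$. The estimates of Section 4 hold on $I'$ as well. They give
$$\|w\|_{\cS_j(\Omega')}\les(\eps_1^2+\|w\|_{\cS_j(\Omega')})\|w\|_{\cS_j(\Omega')}.$$
Thus $w=0$ in $\Omega'$ for small $\sigma$, which is a contradiction.
\end{proof}

Next we solve \eqref{eq} for $\R^m$--valued data that are constant outside a compact set. Recall that smoothness of the data includes compatibility, and that the unfolded pair is then smooth on each side of $y=0$.

\begin{prop}\label{prop:compact}
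There is $\eps_2>0$ with the following properties. Let $p\in\R^m$, and let $\ff$ be compactly supported with $\|\ff\|_{\dot H^1\times L^2}\le\eps_2$. Assume that $(p,0)+\ff$ is the unfolding \eqref{glue} of smooth data.\\
(a) The smooth solution $\phi$ of \eqref{eq} is global, and $\sup_t\|\p\phi(t)\|_{L^2(U)}\les\|\ff\|_{\dot H^1\times L^2}$.\\
(b) Let $\ff^{(n)}$ be a sequence of such pairs, with the same $p$ and with supports in a fixed compact set, which converges in $H^1\times L^2$. Then $(\phi^{(n)}-p)[t]$ converges in $H^1(U)\times L^2(U)$, uniformly on bounded time intervals.
\end{prop}

\begin{proof}
Fix a compact interval $I=[0,T]$ and let $d_k=\|P_k\ff\|_{\dot H^1\times L^2}$. By Bernstein's inequality and compact support, $d_k\les_\ff2^k$. Also $\nabla f,f_1\in H^{1/4}$, since they are piecewise smooth. Therefore
\begin{equation}\label{tails}
\lim_{i\to-\infty}\|P_{\le i}\ff\|_{\cD_i}=0,\qquad\lim_{J\to\infty}\|P_{\ge J}\ff\|_{\cD_J}=0.
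\end{equation}

Choose $i_0$ very negative, and put $\ff_{i_0}=P_{\le i_0}\ff$ and $\ff_i=P_i\ff$ for $i>i_0$. We construct $\psi_i$ inductively, starting from the constant solution $p$. A chain with top $i-1$ is also a chain with top $i$ whose last member is zero. So Proposition~\ref{prop:step}(a) provides $\psi_i$ with data $\ff_i$, and
$$c_i\le(C_1+1)\|\ff_i\|_{\cD_i}\les d_i\qquad(i>i_0).$$
The constant does not depend on $i$. Hence every chain so obtained has size $\les\|\ff\|_{\dot H^1\times L^2}$. This is less than $\eps_1/2$ if $\eps_2$ is small, and the induction continues. For any large $J$, we may instead end the chain at $J$ with $\ff_J=P_{\ge J}\ff$. By \eqref{tails}, its size obeys the same bound and $c_J\to0$ as $J\to\infty$. The end of this chain has data $(p,0)+\ff$.

Let $T^*$ be the maximal time of the smooth solution $\phi$, and let $T'<T^*$, $T'\le T$. On $[0,T']\times\overline U$ the function $\phi-p$ is smooth with compact support, so it extends to an element of $\cS_J$. By Proposition~\ref{prop:step}(b), $\phi$ agrees there with the end of the chain. The energy bound in (a) now follows from \eqref{orth}.

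Suppose that $T^*<\infty$, and take $T=T^*$. The functions $\p_t\phi$ and $\p_x\phi$ solve the linearized equation and are smooth with compact support in $[0,T']\times\overline U$. Their unfolded data are piecewise smooth and compactly supported, and the first components are continuous by compatibility. Hence these data lie in $\cD_J$, and they do not depend on $T'$. By Proposition~\ref{prop:step}(c), $\p_t\phi$ and $\p_x\phi$ are bounded in $\cS_J([0,T']\times U)$, uniformly in $T'<T^*$.

By \eqref{F1} and Sobolev embedding, $\p\p_t\phi$ and $\p\p_x\phi$ are bounded in $L^q(U)$ for $q=2$ and $q=2/(1-\gamma)$, uniformly in $t<T^*$. The equation and the Gagliardo--Nirenberg inequality then give
$$\|\p^2\phi\|_{L^q(U)}\le C_\ff+C\|\p\phi\|_{L^{2q}(U)}^2\le C_\ff+C\|\p\phi\|_{L^2(U)}\|\p^2\phi\|_{L^q(U)}.$$
Since $\|\p\phi\|_{L^2(U)}\les\eps_2$, the last term can be absorbed. As $2/(1-\gamma)>2$, we conclude that $\|\p\phi\|_{L^\infty}+\|\p^2\phi\|_{L^2}$ stays bounded. This contradicts the maximality of $T^*$ and proves (a).

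For (b), the first limit in \eqref{tails} is uniform in $n$, so we may use one $i_0$ for all $n$. Let $\phi^{n,j}$ be the partial sums of the $n$th chain. Using \eqref{orth} and letting $J\to\infty$, we get
$$\sup_{t\in I}\|\p(\phi^{(n)}-\phi^{n,j})\|_{L^2(U)}\les\Big(\sum_{i>j}\|P_i\ff^{(n)}\|_{\dot H^1\times L^2}^2\Big)^{1/2}.$$
The right side tends to zero as $j\to\infty$, uniformly in $n$.

Now fix $j$. Because the supports lie in a fixed compact set, $P_{\le j}(\ff^{(n')}-\ff^{(n)})\to0$ in $\cD_j$ as $n,n'\to\infty$. We apply Proposition~\ref{prop:step}(a) to $\phi^{n,j}$ with these data. The resulting solution has the same data as $\phi^{n',j}$, so it equals $\phi^{n',j}$ in $\Omega$ by Proposition~\ref{prop:step}(b). Hence $\|\phi^{n',j}-\phi^{n,j}\|_{\cS_j(\Omega)}\to0$. This shows that $\p\phi^{(n)}$ is Cauchy in $C(I;L^2(U))$. Integrating in time gives the convergence of $\phi^{(n)}-p$ in $L^2(U)$.
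\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reg}]
Since $\cE$ is increasing, it suffices to consider $T<\infty$. Put $r=2T$ and fix $z_0\in\overline U$. Let $p$ be the mean of $f$ over $B(z_0,3r)$. Let $\kappa_0$ be a cutoff at scale $r$ which equals $1$ on $B(z_0,2r)$ and is supported in $B(z_0,3r)$. By Poincar\'e's inequality,
\begin{equation}\label{loc}
\|(\kappa_0(f-p),\kappa_0f_1)\|^2_{\dot H^1\times L^2}\les\int_{B(z_0,3r)}|\nabla f|^2+|f_1|^2\les\cE(T).
\end{equation}
By Lemma~\ref{lem:approx}(a), an arbitrarily small change of this pair gives smooth data which agree with the original data in $B(z_0,r)$. For small $\eps_0$, Proposition~\ref{prop:compact}(a) provides a global smooth solution. In the cone $K(z_0,r)$ it has the original data and takes values in $M$. By uniqueness in cones, the solutions obtained for different $z_0$ agree on the overlaps. They define the unique smooth solution on $[0,T)\times\overline U$.

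For $t<T$, the cone contains $\{t\}\times(B(z_0,T)\cap\overline U)$. We sum the energy bound of Proposition~\ref{prop:compact}(a) and the first inequality in \eqref{loc} over a lattice of points $z_0$ with spacing $T/2$. This gives
\begin{equation}\label{ebound}
\sup_{t<T}\|\p\phi(t)\|_{L^2(U)}^2\les\cE(\infty).
\end{equation}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wp}]
Let $X$ be the set of finite energy data with $\cE(T)<\eps_0^2$. Part i) of Definition~\ref{def:wp} follows from Lemma~\ref{lem:approx}(b) and Theorem~\ref{thm:reg}.

Suppose that smooth data $(f^{(n)},f_1^{(n)})$ in $X$ converge locally to $(f,f_1)\in X$. In proving convergence of the solutions we may assume $T<\infty$. Fix $z_0$, and localize as in the previous proof, using for all $n$ the mean $p$ of the limit $f$. The means of $f^{(n)}$ converge to $p$, so the localized pairs have norm $\les\eps_0$ for large $n$. They converge in $H^1\times L^2$. We make the correction of Lemma~\ref{lem:approx}(a) smaller than $1/n$. By Proposition~\ref{prop:compact}(b) and uniqueness in cones, $\phi^{(n)}[t]$ converges in $H^1\times L^2$ on $B(z_0,T)\cap U$, uniformly for $t<T$.

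Interlacing two sequences shows that the limit $\phi$ depends only on $(f,f_1)$. A diagonal argument shows that the extended map is continuous. The limit takes values in $M$ and has the prescribed traces. It solves \eqref{eq}, since the nonlinearity converges in $L^1_{loc}$. Finally, \eqref{ebound} passes to the limit along the approximations of Lemma~\ref{lem:approx}(b).
\end{proof}

\section{Appendix}

We collect four auxiliary facts. The first is classical, see \cite{Str}. It also follows from the fact that $|\zeta|^{2s}$ is an $A_2$ weight in $\eta$, uniformly in $\xi$. The second is the basic null frame estimate of \cite{Tat1}.

\begin{lemma}\label{lem:cut}
For $|s|<\frac12$, multiplication by $\chi_+$ is bounded on $\dot H^s(\R^2)$. Hence so are the odd and even extensions from $U$.
\end{lemma}

\begin{lemma}\label{lem:null}
For $\omega\in\mathbb S^1$, $D>0$ and $\sigma\in\R$,
$$\int_{|\zeta/|\zeta|-\omega|\ge D}|\wh G(|\zeta|+\sigma,\zeta)|^2\,d\zeta\les D^{-2}\|G\|^2_{L^1_\omega L^2}.$$
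\end{lemma}

\begin{proof}
Multiplying $G$ by $e^{-i\sigma t}$, we may take $\sigma=0$. By Minkowski's inequality it suffices to consider an $L^2$ density on one plane $t+\omega\cdot z=c$. Then $|\wh G|$ is an $L^2$ function of the projection of $(\tau,\zeta)$ along $(1,\omega)$. On the relevant part of the cone this projection is injective, and its Jacobian is $\sim1-\omega\cdot\zeta/|\zeta|\ges D^2$.
\end{proof}

For real numbers we have the rearrangement inequality
\begin{equation}\label{sort}
|a-c|+|b-d|\ge|\max(a,b)-\max(c,d)|+|\min(a,b)-\min(c,d)|.
\end{equation}

\begin{lemma}\label{lem:index}
Let $j_2\le j_3$, $J=\max(j_1,j_3)$, $j_*=\min(j_1,j_3)$ and $K=\max(k_1,k_2,k_3)$. Then
$$\sum_{r=1}^3|k_r-j_r|+(k_1-k_2)_+\ge|K-J|+\max(0,\,j_*-j_2,\,k_1-j_2).$$
\end{lemma}

\begin{proof}
Let $k'=\min(k_1,k_3)$ and $k''=\max(k_1,k_3)$. Two applications of \eqref{sort} give
$$\sum_r|k_r-j_r|\ge|K-J|+|k'-j_*|+|\min(k'',k_2)-j_2|.$$
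Since $\min(k'',k_2)\ge k_1-(k_1-k_2)_+$, the left side of the claim is at least
$$|K-J|+|k'-j_*|+(k_1-j_2)_+.$$
As $k'\le k_1$, the last two terms add up to at least $j_*-j_2$.
\end{proof}

\begin{lemma}\label{lem:approx}
(a) Let $(f,f_1)$ be smooth data, $p\in\R^m$ and $z_0\in\overline U$. Let $\kappa_0$ be a smooth cutoff which equals $1$ on $B(z_0,2r)$ and is supported in $B(z_0,3r)$. There are pairs $\ff$ supported in $B(z_0,5r)$, arbitrarily close to $(\kappa_0(f-p),\kappa_0f_1)$ in $H^1\times L^2$, such that $(p,0)+\ff$ is the unfolding of smooth $\R^m$--valued data and equals $(f,f_1)$ in $B(z_0,r)$.\\
(b) All finite energy data for \eqref{WM} are local limits of smooth data for \eqref{WM} such that $(\nabla f,f_1)$ converges in $L^2(\R^2)$.
\end{lemma}

\begin{proof}
(a) Let $\tilde g$ be the boundary part of $p+\kappa_0(f-p)$. Extend the initial part of the cut off data smoothly to $\R^2$, equal to $(p,0)$ outside $B(z_0,4r)$. Let $\Phi$ be the local smooth solution of \eqref{eq} on the whole plane with these Cauchy data. Compatibility means that $\Phi(t,x,0)-\tilde g(t,x)$ vanishes to infinite order at $t=0$. This holds when $(x,0)\in B(z_0,2r)$, and the difference is $O(t)$ for all $x$.

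Let $\kappa_1$ equal $1$ on $B(z_0,\frac32r)$ and be supported in $B(z_0,2r)$. Replace $\tilde g$ by
$$\tilde g+\chi(t/\sigma)(1-\kappa_1(x,0))(\Phi(t,x,0)-\tilde g).$$
The new data are compatible to all orders. For small $\sigma$ they are unchanged in $B(z_0,r)$ and have the required support. The change has $H^1$ norm $O(\sigma^{1/2})$.

(b) We follow \cite{SU}. Let $\Pi$ be the nearest point projection to $M$, and let $f^\sigma$ be a mollification of $f$ at scale $\sigma$. By Poincar\'e's inequality, $\operatorname{dist}(f^\sigma,M)\les\cE(\sigma)^{1/2}\to0$ uniformly. So $\Pi(f^\sigma)$ is smooth, its gradient lies in every $H^k$, and $\nabla\Pi(f^\sigma)\to\nabla f$ in $L^2$. Approximate $\phi_1$ in $L^2$ by $C_c^\infty(U)$ functions, and project these to the tangent spaces along $\Pi(f^\sigma)$.

It remains to restore compatibility. Let $\Phi$ be the local smooth wave map on the whole plane with these Cauchy data, and let $\tilde g$ be the boundary part of $\Pi(f^\sigma)$. Replace $\tilde g$ by
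$$\Pi\big(\tilde g+\chi(t/\sigma')(\Phi(t,x,0)-\tilde g)\big).$$
As in (a), the data become compatible, and the change tends to zero in $H^1$ as $\sigma'\to0$.
\end{proof}

\end{document}
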